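\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ZZ}{{\mathbf Z}_2}
\newcommand{\ve}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\centerline{\LARGE\bf Sofic shifts in the plane}
\medskip
\centerline{\LARGE\bf without characteristic measures}

\vskip .3in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract:}
A probability measure on a shift is characteristic when all the automorphisms of the shift preserve it. Frisch and Tamuz raised the problem of finding a shift, over some countable group, with no such measure. We show that examples exist already among sofic shifts over $\Z^2$. For any $\delta>0$ we construct one with $\exp(O(n^{1+\delta}))$ patterns of size $n\times n$, and the exponent $1$ cannot be lowered. The main step is to force, by local rules, the equality of more copies of the same data than could be joined by wires in the plane. We also prove that our automorphisms cannot all be lifted to a cover of finite type.

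\section{Notations}

A {\it shift} is a non-empty closed translation invariant subset $X$ of $A^{\Z^d}$, where $A$ is finite. We take $d=2$ unless otherwise stated. A shift is {\it of finite type} if it is defined by finitely many forbidden patterns. It is {\it sofic} if it is the image of a shift of finite type, called a {\it cover}, under a letter-to-letter map. Products, non-empty intersections and letter-to-letter images of sofic shifts are sofic. We write $P_X(n)$ for the number of $n\times n$ patterns of $X$, and $\Aut(X)$ for the group of homeomorphisms of $X$ commuting with the translations.

The ring of $2$-adic integers is $\ZZ$ and its valuation is $\val$. The {\it digits} of $t\in\ZZ$ are the $t_h\in\{0,1\}$ such that $t=\sum_{h\ge0}t_h2^h$, and $t\bmod 2^n$ is taken in $[0,2^n)$.

We need the following theorem of Mozes [Moz89] (see also [AS14]):

\begin{theorem}\label{mozes}
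Let $\tau$ send each letter of $A$ to a $2\times2$ square of letters of $A$. The configurations which are, for every $n$, a translate of an image under $\tau^n$ form a sofic shift.
\end{theorem}

\begin{definition}
A Borel probability measure on $X$ is {\it characteristic} if it is invariant under $\Aut(X)$.
\end{definition}

\begin{example}\label{periodic}
The points of $X$ fixed by a given subgroup of finite index of $\Z^d$ form a finite $\Aut(X)$-invariant set. Sofic shifts over $\Z$ contain periodic points, so each of them has a characteristic measure.
\end{example}

\section{Presentation of the results}

Characteristic measures were introduced by Frisch and Tamuz [FT22]. Their main theorem gives one on every zero entropy shift over $\Z$, and on every shift over $\Z^2$ such that
\begin{equation}\label{FT}
\liminf_{n\to\infty}\frac1n\log P_X(n)=0 .
\end{equation}
They asked whether all shifts over $\Z$ have one, and added that they knew no shift without one over any countable group. Over $\Z$, further classes with characteristic measures were found in [CK21], [CKP23] and [CCKP26]. In the other direction, Frisch, Seward and Zucker [FSZ22] constructed minimal flows without characteristic measures for all countably infinite groups, using a Cantor set as alphabet.

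We do not treat the question over $\Z$. We give examples over $\Z^2$ which have a finite alphabet and are described by finitely many local rules.

\begin{theorem}\label{main}
For any $\delta>0$ there is a sofic shift $Y$ over $\Z^2$ with $\log P_Y(n)=O(n^{1+\delta})$ and with no characteristic measure. More precisely, there are a partition of $Y$ into translation invariant clopen sets $U_1,U_2,U_3$ and involutions $\varphi_1,\varphi_2,\varphi_3\in\Aut(Y)$ such that $\varphi_\ell(U_\ell)=Y\setminus U_\ell$.
\end{theorem}

A characteristic measure would give mass $1/2$ to each of the three sets, which is impossible. The shift $Y$ has zero entropy when $\delta<1$, and (\ref{FT}) shows that $1+\delta$ cannot be replaced by an exponent smaller than $1$. Extending the configurations constantly along further axes, and using Example \ref{periodic}, we get:

\begin{corollary}
All sofic shifts over $\Z^d$ have a characteristic measure if and only if $d=1$.
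\end{corollary}

Section \ref{hier} contains a general criterion for soficity. In Section \ref{shift} we define $Y$ and the involutions. A point of $Y$ stores an infinite reduced word of the group $\Z/2*\Z/2*\Z/2$, and the involutions act on this word by left multiplication. For this action to be local, the $k$-th letter is repeated within distance $O(k)$ of every site.

The difficulty is to force these copies to be equal. Joining the copies of the $k$-th letter takes wires of density about $1/k$, and $\sum 1/k$ diverges. In Section \ref{sums} we let all the letters use the same wires. These wires only deliver row sums and column sums, and a convexity argument shows that this is enough. Section \ref{end} ends the proof of Theorem \ref{main}.

\begin{remark}
Several ingredients come from elsewhere. The letters move along H-trees, as in circuit layout. The convexity argument is Behrend's [Beh46]; it was used for communication protocols in [CFL83] and for testing equality in networks in [AES17]. Recovering an array from its line sums is the subject of discrete tomography (see [FLRS91]). Using registers whose content is arbitrary and must be restored is the idea of catalytic computation [BCKLS14].
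\end{remark}

In Section \ref{sft} we show that the situation of Theorem \ref{main} cannot occur in a planar shift of finite type:

\begin{proposition}\label{nolift}
If $X$ is a shift of finite type over $\Z^2$, the algebra of its translation invariant clopen subsets carries an $\Aut(X)$-invariant finitely additive probability. In particular, there is no cover of $Y$ to which $\varphi_1,\varphi_2,\varphi_3$ all lift as automorphisms.
\end{proposition}

Section \ref{open} states the problem that remains for shifts of finite type.

\section{A lemma concerning hierarchies of labels}\label{hier}

\begin{definition}
A {\it hierarchy} is a sequence of square grids on $\Z^2$. The grid of level $n\ge0$ has {\it blocks} of side $r=2^n$, and for $n\ge1$ each block is the union of four blocks of level $n-1$, its {\it children}. A {\it labelling} gives a finite word to each block. A {\it verifier} is a multitape Turing machine which accepts or rejects a block after receiving $n$ and the labels of the block, of its eight neighbours and of its children.
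\end{definition}

The next lemma is in the tradition of [Rob71] and [DRS12]. Much more general statements of this kind are due to Callard, Guillon, Paviet Salomon and Vanier [CGPV26]. We give a direct proof of the case we need.

\begin{lemma}\label{labels}
Fix rational numbers $0<\kappa<1$ and $c_1>0$, and allow at level $n$ only labels of length at most $c_1r^{1-\kappa}$. Suppose that the verifier halts in $O(r^{1-\kappa})$ steps. Then the labellings of level $0$ which extend to a labelling of some hierarchy with all blocks accepted form, if there are any, a sofic shift.
\end{lemma}

\begin{proof}
For $\omega\in\ZZ^2$, attach to each site $v$ the point $p=v+\omega$. Record at $v$ the numbers $\min(\val p_1,2)$, $\min(\val p_2,2)$ and $\val p_1-\val p_2$ truncated to $[-2,2]$, the last being arbitrary at $p=0$. The record at $p$ determines the records on $2p+\{0,1\}^2$. By Theorem \ref{mozes} these configurations, as $\omega$ varies, form a sofic shift.

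Call {\it $g$-square} a square of side $2^g$ whose lower left corner has $p\equiv0\pmod{2^g}$. For $g\ge1$ the centres of the $g$-squares are the sites with $\val p_1=\val p_2=g-1$. So the centres are visible in the records, and a row or column meets centres for at most one value of $g$. Write a symbol of a fixed finite alphabet at each centre. On each horizontal or vertical segment between consecutive centres, copy the symbols of its two ends. The symbols of the $0$-squares are written on a separate track.

A vertical segment between the centres of two $(g+1)$-squares has exactly two sites with $\val p_1-\val p_2=1$. There it crosses the segment joining the two upper subsquares of the lower square, and the segment joining the two lower subsquares of the upper square. Hence we can impose locally any rules, the same for all $g\ge1$, which relate the symbol of a $g$-square to the symbols of the adjacent $g$-squares and of its four subsquares.

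Fix an integer $D\ge1/\kappa$. Let each $g$-square record, for $Dg\le n\le D(g+1)$, the parities of the row and column of the grid of level $n$ in which it lies. We require that the parities of level $0$ alternate, that a parity of level $n+1$ changes exactly where the corresponding parity of level $n$ passes from $1$ to $0$, and that a $g$-square has the same parities of level $Dg$ as its subsquares. The parities then describe a hierarchy. Every hierarchy is obtained, since it is the family of all $g$-squares for some $\omega$.

The $g$-squares treat the levels $Dg\le n<D(g+1)$ on $D$ separate tracks. A block of such a level is an array of $w\times w$ squares, where $w=r/2^g\ge r^{1-\kappa}$. Write $n$ and the label from left to right in this array, a bounded number of characters in each column, repeated along the column. In the $3w\times3w$ array formed by a block and its neighbours, copy the words needed by the verifier vertically to the bottom row. Above them, draw an accepting computation of a machine which checks the levels and the lengths and then runs the verifier. Each line of this space-time diagram displays the transition being used, so the diagram is locally checkable even with several heads. The computation takes $O(w)$ steps and cells, so it fits if each square holds a bounded rectangle of the diagram. For each level a square lies in nine such arrays, and the alphabet remains finite.
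\end{proof}

\section{A shift with three involutions}\label{shift}

Fix an even integer $C\ge\max(1024,1/\delta)$. For $t\in\ZZ$ put
$$o(t)=\sum_{h\ge0}t_h2^{C(h+1)+1},\qquad K=o(\ZZ).$$
We have
\begin{equation}\label{o}
\val(o(t)-o(t'))=C(\val(t-t')+1)+1,
\end{equation}
and $K$ meets at most $2^{n/C}$ classes modulo $2^n$. The digits of even index of $o(t)$ vanish. Hence a $2$-adic integer is congruent to some $o(t)+4^j$ modulo $2\cdot4^j$ for at most one $j$, and for none if it belongs to $K$.

\subsection{Moves and particles}

A {\it move} is an integer $i=4j+c$, with {\it level} $j\ge64$ and {\it type} $c\in\{0,1,2,3\}$. Types are read modulo $4$. To the move we attach an axis and three integers:
$$\begin{array}{c|cccc}
c&0&1&2&3\\ \hline
\text{axis}&\text{horizontal}&\text{horizontal}&\text{vertical}&\text{vertical}\\
N_i/4^j&1&2&1&2\\
H_i/4^j&1&1&4&4\\
k_i/4^j&2&3&5&6
\end{array}$$
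Thus $k_{i+1}=k_i+N_i$. We drop the index $i$ from $N_i$ and $H_i$ when the move is fixed. Let $p_\parallel$ be the coordinate of $p\in\ZZ^2$ along the axis and $p_\perp$ the other one. For $\ve=\pm1$ and $0\le e\le N$ put
$$Q_i^\ve(e)=\{p\in\ZZ^2:\ p_\parallel\equiv\ve(N+e)\ (\mathrm{mod}\ 4N),\quad p_\perp\equiv H\ (\mathrm{mod}\ 2H)\}$$
and $G_i=Q_i^+(0)\sqcup Q_i^-(0)$. The table gives
\begin{equation}\label{merge}
Q_i^+(N_i)=Q_i^-(N_i)=G_{i+1}.
\end{equation}
The translate of a set $Q$ by $(o(t),o(t))$ is written $Q+o(t)$.

Let $z\in\ZZ$, and let $\theta=(\theta_k)_{k\ge k_{256}}$ be a {\it reduced} word on $\{1,2,3\}$, which means that $\theta_k\ne\theta_{k+1}$. A {\it channel} is a pair $(c,\ve)$. For $k=k_i+e$ with $0\le e<N_i$, the {\it particles of depth $k$} in the channel $(c,\ve)$ are the points of
$$Q_i^\ve(e)+o(z-k).$$
They will carry the letter $\theta_k$. The translations $o(z-k)$ keep deep particles far from each other, which is needed in Section \ref{end}.

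The following coordinates remove these translations. Fix a channel and let $\lambda=N_i/H_i$, which depends only on $c$. Put
$$\xi=\ve p_\parallel,\qquad \eta=\xi+\lambda p_\perp ,$$
$$\Phi(t)=t+\ve\,o(z-t),\qquad\Psi(t)=t+(\ve+\lambda)\,o(z-t).$$
By (\ref{o}), $\Phi$ and $\Psi$ are isometries of $\ZZ$, hence bijections. We set $a=\Phi^{-1}(\xi)$ and, when $\eta\in\ZZ$, $b=\Psi^{-1}(\eta)$. Any relation involving $b$ is understood to be false when $\eta\notin\ZZ$. Since $\eta-\Psi(a)=\lambda(p_\perp-o(z-a))$, we have
\begin{equation}\label{ab}
\val(b-a)=\val\lambda+\val(p_\perp-o(z-a)).
\end{equation}

\begin{lemma}\label{coord}
A point is a particle of depth $k_i+e$, where $0\le e<N$, if and only if
$$a\equiv N+e\pmod{4N}\qquad\text{and}\qquad b\equiv a+N\pmod{2N}.$$
In particular, in a given channel a point is a particle of at most one depth.
\end{lemma}

\begin{proof}
Let $t=z-k_i-e$. As $4^j$ divides $k_i$ and $N$, (\ref{o}) gives $o(t)\equiv o(z-N-e)$ modulo $8\cdot4^j$, which is a multiple of $4N$ and of $2H$. The condition on $p_\parallel$ therefore reads $\xi\equiv\Phi(N+e)\pmod{4N}$, that is $a\equiv N+e\pmod{4N}$. When it holds, the condition on $p_\perp$ reads $\val(p_\perp-o(z-a))=\val H$. This implies $\eta\in\ZZ$, and we conclude by (\ref{ab}).
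\end{proof}

\subsection{Gates and definition of $Y$}

For $i>256$, we say that $p$ is a {\it gate} of the move $i$ if the set
$$T(p)=\{t\in\ZZ:\ p\in G_i+o(t)\}$$
is not empty. The coordinate $p_\perp$ shows that $p$ is a gate for at most one move of each type. By (\ref{o}), $T(p)$ is a coset of some subgroup $2^h\ZZ$. For $t\in T(p)$ define $\ve(t)$ by $p\in Q_i^{\ve(t)}(0)+o(t)$. On $T(p)$ the residue of $o(t)$ modulo $2N$ is fixed, and $\ve(t)$ is given by the next digit. So, by (\ref{o}) again, either $\ve(t)$ is constant or it changes each time $t$ increases by $2^h$. In the second case the gate is {\it alternating}. The {\it sign} of the gate is $\ve(t)$, where $t$ is the first element of $T(p)$ in the sequence $z-k_i+1,\ z-k_i+2,\dots$

Let $F=\{0,1,2,3\}$, with the bitwise addition $\oplus$. A symbol of $Y$ has the following components:
\begin{itemize}
\item a {\it marker} in $(\Z/4^{65}\Z)^2$;
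\item for each channel, an element of $F$;
\item for each type $c$, a {\it slot}. It contains a {\it buffer} in $F^2$ and, possibly, a gate given by its sign and by whether it is alternating.
\end{itemize}
The {\it model} of $(z,\theta)$ gives a symbol to each $p\in\ZZ^2$. The marker is $p\bmod4^{65}$. A channel contains $\theta_k$ at its particles of depth $k$, and $0$ elsewhere. The gates are those defined above, and all buffers are zero.

At the point $p$, the channels of type $c$ are {\it free} if the corresponding coordinate $p_\perp$ lies in $K$. The slot $c$ is free if the channels of types $c-1$ and $c$ are all free. No particle lies in a free channel. By (\ref{merge}), at a gate of type $c$ of the model no channel of type $c-1$ or $c$ is free.

\begin{definition}
For $\omega\in\ZZ^2$, let $Y(\omega,z,\theta)$ be the set of configurations which agree, at each site $v$, with the model at $p=v+\omega$ in all the components that are not free. The set $Y$ is the union of all the $Y(\omega,z,\theta)$, and $U_\ell$ is the union of those for which $\theta$ begins with $\ell$.
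\end{definition}

The set $Y$ is translation invariant, and we shall see in Section \ref{end} that it is closed. Since $4^{65}$ divides $o(t)$, the markers locate the particles of least depth. So the first letter of $\theta$ can be read in any square of side $4^{65}$, and the $U_\ell$ form an invariant clopen partition of $Y$.

\begin{lemma}\label{count}
We have $\log P_Y(n)=O(n^{1+1/C})$.
\end{lemma}

\begin{proof}
Consider a square of side $r$, a power of $2$. At most $2r^{1/C}$ of its rows and columns have a coordinate congruent modulo $r$ to an element of $K$, and we allow any symbols on them. At the other sites no component is free, and all particles and gates satisfy $4^j<r$. The symbols there are determined by the markers, by $\omega$ and $z$ modulo $8r$, and by the $\theta_k$ with $k<8r$.
\end{proof}

\subsection{The involutions}

For $\ell\in\{1,2,3\}$, let $\Pi_\ell$ be the composition of the following four steps.
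\begin{enumerate}
\item Translate the content of each channel $(c,\ve)$ by $\ve$ along its axis.
\item At each gate of type $c$, exchange the buffer with the pair of channels $(c-1,\pm)$.
\item At each gate of type $c$, with sign $\ve$ and buffer $(x_+,x_-)$, move the content of the channels $(c,\pm)$ to the buffer. Put $x_+$ in the channel $(c,\ve)$ and $x_+\oplus x_-$ in the channel $(c,-\ve)$. Reverse the sign if the gate is alternating and $(x_+,x_-)\ne(0,0)$.
\item For $\ve=\pm1$, add $\ell$ to the channel $(0,\ve)$ at the sites of $Q_{256}^\ve(0)$.
\end{enumerate}
Each step is a local invertible map on arbitrary configurations, commuting with the translations. For step 3, note that $(x_+,x_-)=(0,0)$ exactly when both new channel values are zero, so the old sign can be recovered.

\begin{lemma}\label{push}
If $\theta$ does not begin with $\ell$, then $\Pi_\ell$ maps $Y(\omega,z,\theta)$ onto $Y(\omega,z+1,\ell\theta)$.
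\end{lemma}

\begin{proof}
The four steps never mix free components with the others, and they act bijectively on the free ones. It is therefore enough to follow the model.

In passing from $(z,\theta)$ to $(z+1,\ell\theta)$, each letter gains one unit of depth and keeps its value of $t=z-k$. Step 1 carries it from $Q_i^\ve(e-1)+o(t)$ to $Q_i^\ve(e)+o(t)$, where $1\le e\le N$. Suppose that a point of the latter set is a gate of type $c$ or $c+1$, with parameter $t'$. By (\ref{merge}) and the coordinate $p_\perp$, it is a gate of the move $i$ or $i+1$, and $o(t)\equiv o(t')\pmod{2H}$. Since $N$ divides $2H$, the coordinate $p_\parallel$ gives $e=N$. So the letters with $e<N$ are left in their correct positions by steps 2 and 3.

A letter with $e=N$ occupies both channels $(c,\pm)$ at the points of $G_{i+1}+o(t)$, where $t=z-k_{i+1}+1$. These are the gates of the move $i+1$ with $t\in T(p)$, and their sign is $\ve(t)$. Step 2 puts all such letters in buffers. After it, the channels of the type of any gate are empty at that gate. Step 3 then puts the letter in the channel $(c+1,\ve(t))$ only, empties the buffer, and replaces the sign by $\ve(t+2^h)$. The gates with $t\notin T(p)$ keep their sign. All this agrees with the new model. Step 4 supplies its first letter.
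\end{proof}

We define $\varphi_\ell=\Pi_\ell$ on $Y\setminus U_\ell$ and $\varphi_\ell=\Pi_\ell^{-1}$ on $U_\ell$. By Lemma \ref{push}, this is a continuous involution of $Y$ which commutes with the translations and exchanges $U_\ell$ with its complement. It remains to prove that $Y$ is a sofic shift.

\section{Checking the letters by row and column sums}\label{sums}

In this section we fix $\omega$, $z$, $\theta$ and one channel. We identify a site $v$ with the pair $(\xi,\eta)$ of the point $v+\omega$. Since $2/\lambda$ is an integer, adding even integers to $\xi$ and $\eta$ gives another site. We consider an arbitrary function $x$ from the sites to $F$, and call it {\it correct} at a particle of depth $k$ if its value there is $\theta_k$.

\subsection{Stages, packets and cells}

For $s\ge6$, the {\it stage} $s$ consists of the levels $2^s\le j<2^{s+1}$. We put $q=2^{12}$ and, omitting the index $s$ when possible,
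$$u=4^{2^s},\qquad L=8\log_2u,\qquad W=u^{1/8},\qquad m=u^7,\qquad R=u^{128}.$$
These are powers of $2$, with $LW\le u^{1/4}$, $4^L=u^{16}$, $q^L=u^{96}$ and $R_s=u_{s+7}$. In the stage $s$ we have $u\le N\le u^2/2$ and $k<2u^2$. By (\ref{o}) and $C\ge1024$,
\begin{equation}\label{transl}
\begin{array}{l}
\text{adding a multiple $d$ of $W$ to $\xi$ adds $d$ to $a$ modulo $R$,}\\
\text{and the same holds for $\eta$ and $b$.}
\end{array}
\end{equation}

A particle $(\xi,\eta)$ of stage $s$ is a {\it leader} if $a\bmod LW<W$. Its {\it packet} is formed by the sites $(\xi+hW,\eta+hW)$, $0\le h<L$. By Lemma \ref{coord} and (\ref{transl}), the packets partition the particles of the stage, and the packet of a leader of depth $k$ has depths $k+hW$. Its {\it value} is
$$V=\sum_{h<L}4^h\,x(\xi+hW,\eta+hW)<u^{16}.$$
So $x$ is correct on the packet exactly when $V$ equals $V_k=\sum_{h<L}4^h\theta_{k+hW}$. We put
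$$E(V)=V+u^{32}V^2 .$$

Let $k=k_i+e$ be the depth of a leader. A {\it corner of depth $k$} is a site $(\xi_0,\eta_0)$ such that $a\equiv b\equiv e\pmod{4N}$ and such that $\xi_0\bmod m$ and $\eta_0\bmod m$ lie in $[ku^4,ku^4+4N)$. These conditions prescribe two residues modulo $m$ of the same parity. Hence the corners of depth $k$ form a coset of $(m\Z)^2$. The {\it cell} of a corner is the set of sites $(\xi_0+d,\eta_0+d')$ with $d,d'$ even in $[0,m)$. By Lemma \ref{coord} and (\ref{transl}), each leader of depth $k$ lies in a cell of depth $k$, and such a cell contains
$$M=m^2/(8N^2)$$
of them, namely those with $d\equiv N\pmod{4N}$ and $d'\equiv0\pmod{2N}$.

\subsection{The conditions $(\mathcal C)$}

We use seven pairs $(\alpha,\beta)$ of functions from the sites to $\{0,\dots,q-1\}$, called {\it wires}. Their {\it jumps} are the integers
$$\Delta\alpha(\xi,\eta)=\alpha(\xi,\eta+2)-\alpha(\xi,\eta),\qquad
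\Delta\beta(\xi,\eta)=\beta(\xi+2,\eta)-\beta(\xi,\eta).$$
The stage $s$ uses the pair number $s\bmod7$, and every formula concerning this stage refers to that pair.

For a given cell, let $\chi(d)$ be $1$ if $d\equiv N\pmod{4N}$, $-1$ if $d\equiv3N\pmod{4N}$, and $0$ otherwise. Write $\xi_h=\xi_0+hW$ and $\eta_h=\eta_0+hW$, and set
\begin{equation}\label{bulk}
S=\sum_{h<L}q^h\sum_{d,d'}\bigl(\chi(d)\Delta\alpha-\chi(d')\Delta\beta\bigr)(\xi_h+d,\eta_h+d').
\end{equation}
Let $S^*$ be the part of this sum which comes from the sites with $a\equiv b\pmod R$. The sum (\ref{bulk}) telescopes:
\begin{equation}\label{border}
\begin{split}
S=\sum_{h<L}q^h\sum_d\chi(d)\bigl[\,&\alpha(\xi_h+d,\eta_h+m)-\alpha(\xi_h+d,\eta_h)\\
&-\beta(\xi_h+m,\eta_h+d)+\beta(\xi_h,\eta_h+d)\bigr].
\end{split}
\end{equation}
The sites which occur in (\ref{border}) with $\chi(d)\ne0$ are the {\it border sites} of the cell. They satisfy $a\equiv b\equiv e+hW\pmod N$.

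\begin{definition}
The function $x$ and the wires satisfy the conditions $(\mathcal C)$ if:

i) at each site where $a=b$ does not hold, $x$ vanishes unless the site is a particle, and the jumps of a pair vanish unless the site is a particle of a stage using this pair;

ii) for each packet, with leader $(\xi,\eta)$ and value $V$,
$$\sum_{h<L}q^h\Delta\alpha(\xi+hW,\eta+hW)\equiv\sum_{h<L}q^h\Delta\beta(\xi+hW,\eta+hW)\equiv E(V)\pmod{q^L};$$

iii) for each cell of depth $k$, we have $S-S^*\equiv M\,E(V_k)\pmod{q^L}$.
\end{definition}

\begin{proposition}\label{tomo}
If $(\mathcal C)$ holds, then $x$ is correct at all particles. Conversely, if $x$ is the content of the channel in the model, there are wires for which $(\mathcal C)$ holds.
\end{proposition}

The proof occupies the next two subsections.

\subsection{A lemma which shows that a correct stage restores its wires}

\begin{lemma}\label{restore}
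Assume i) and ii), and that $x$ is correct in all stages up to $s$. Let $(\xi,\eta)$ be a site with $a\equiv b\pmod{R_s}$. Then the sum of $\Delta\alpha$ over the particles of stage $s$ on the segment $\{(\xi,\eta+d):\ d\text{ even},\ 0\le d<R_s\}$ is zero. The same holds for $\Delta\beta$, with the roles of $\xi$ and $\eta$ exchanged.
\end{lemma}

\begin{proof}
We treat $\alpha$, by induction on $s$; the proof for $\beta$ is the same. The segment belongs to a family $I_0,\dots,I_{L-1}$, where $I_h=I_0+(hW,hW)$ and $a\bmod LW<W$ on $I_0$. By (\ref{transl}) and since $\Psi$ is an isometry, the relation $a\equiv b\pmod R$ holds at the first site of $I_h$ and at no other. So the first site is not a particle of stage at most $s$. By i) and $R_s=u_{s+7}$, the jumps at the other sites all come from the stages $s,s-7,s-14,\dots$

For such a stage $s'<s$, cut $I_h$ into segments of length $R_{s'}$. The induction hypothesis shows that this stage contributes zero. Hence the sum of the jumps of stage $s$ on $I_h$ is $f'_h-f_h$, where $f_h$ is the value of $\alpha$ at the second site of $I_h$ and $f'_h$ its value at the site following $I_h$.

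The particles of stage $s$ on the segments $I_h$ form the packets whose leaders lie on $I_0$. By ii), $\sum_hq^h(f'_h-f_h)$ is congruent modulo $q^L$ to the sum of $E(V)$ over these packets. Since $x$ is correct, the leaders on $I_0$ and their values have period $2u^2$ in $\eta$. The number of periods is $R/(2u^2)$, a multiple of $q^L$. Therefore $\sum q^hf'_h\equiv\sum q^hf_h\pmod{q^L}$. Both sides are expansions in base $q$, so $f'_h=f_h$ for all $h$.
\end{proof}

\subsection{Computation of $S-S^*$ and end of proof of Proposition \ref{tomo}}

\begin{lemma}\label{flux}
Assume i) and ii), and that $x$ is correct at all levels smaller than $j$. For a cell of level $j$ and depth $k$, $S-S^*$ is congruent modulo $q^L$ to the sum of $E(V)$ over the $M$ leaders of depth $k$ in the cell.
\end{lemma}

\begin{proof}
Let $s$ be the stage of $j$. By i) and Lemma \ref{coord}, $S-S^*$ is the contribution to (\ref{bulk}) of the particles of stages $s,s-7,\dots$ Now (\ref{bulk}) is a combination of sums of jumps along segments of length $m$ which start at border sites. For $s'\le s-7$ the number $R_{s'}$ divides both $N$ and $m$. By Lemma \ref{restore}, the stage $s'$ contributes zero.

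Consider the stage $s$. At the site $(\xi_0+d,\eta_0+d')$ we have $a\equiv e\pmod N$ if $\chi(d)\ne0$, and $b\equiv e\pmod N$ if $\chi(d')\ne0$. In both cases, $(\xi_h+d,\eta_h+d')$ is a particle of stage $s$ exactly when $(\xi_0+d,\eta_0+d')$ is a leader of stage $s$. So ii) gives
$$S-S^*\equiv\sum\bigl(\chi(d)-\chi(d')\bigr)E(V)\pmod{q^L},$$
where the sum is over the leaders of stage $s$ in the cell. We separate them according to their level, using Lemma \ref{coord}. By (\ref{transl}) and the isometry property, $\chi(d)=\chi(a-e)$ and $\chi(d')=\chi(b-e)$.

- At a level greater than $j$ we have $a\equiv b\pmod{4N}$, so the coefficient is zero.

- At a level smaller than $j$, the leaders and their values have period $2N$ in $d$ and in $d'$, because $x$ is correct. As $\chi(d+2N)=-\chi(d)$ and $4N$ divides $m$, their total contribution is zero.

- At level $j$ we have $a\bmod4N\in[N,2N)$ and $b\bmod2N\in[0,N)$. So $\chi(b-e)=0$, while $\chi(a-e)$ is $1$ if the depth is $k$ and $0$ otherwise.
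\end{proof}

We can now prove Proposition \ref{tomo}. Assume $(\mathcal C)$, and suppose by induction that $x$ is correct at the levels smaller than $j$. For a cell of level $j$ and depth $k$, Lemma \ref{flux} and iii) give $\sum E(V)\equiv M\,E(V_k)$ modulo $u^{96}$. As $M<u^{14}$ and all values are less than $u^{16}$, both sides lie in $[0,u^{96})$, so they are equal. Moreover $\sum V$ and $MV_k$ are less than $u^{32}$. It follows that
$$\sum V=MV_k\qquad\text{and}\qquad\sum V^2=MV_k^2 .$$
Thus $\sum(V-V_k)^2=0$, and $x$ is correct at level $j$.

Conversely, let $x$ be given by the model. By Lemma \ref{flux} it is enough to satisfy i) and ii), and by compactness it is enough to obtain ii) for a given finite set of packets. We construct $\alpha$ in the direction of increasing $\eta$, starting from $0$ and making no jump outside these packets. The members of a packet are met in the order $h=0,1,\dots,L-1$. At the member $h$, the $q$ possible next values of $\alpha$ give all residues of the jump modulo $q$. We choose the one for which the congruence in ii) holds modulo $q^{h+1}$. We construct $\beta$ in the same way, in the direction of increasing $\xi$. \qed

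\section{Soficity of $Y$ and end of proof of Theorem \ref{main}}\label{end}

We apply Lemma \ref{labels}. At each site we write an {\it extended symbol}. It consists of a symbol of the alphabet of $Y$, the values and the jumps of the wires of the eight channels, and two bits, the {\it row flag} and the {\it column flag}. The agreement of the jumps with the values is a condition of finite type, which we impose separately.

\subsection{Two sparse families}

Let $Z_n$ be the set of sites at which one of the following holds:
\begin{align}
&a\equiv b\pmod{2^{4n}}\quad\text{for some channel},\label{z1}\\
&p_1\equiv p_2\equiv o(t)\pmod{2^n}\quad\text{for some }t.\label{z2}
\end{align}
These sets decrease, and $Z_0$ contains all the sites.

\begin{lemma}\label{sparse}
Let $B$ be a square of side $r=2^n$. Then $|B\cap Z_n|=O(r^{1-3/C})$. For each stage with $u^{1/4}\le r\le u^8$, the number of cells having a border site in $B$ is $O(r^{1/2})$.
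\end{lemma}

\begin{proof}
At most $r^{1/C}$ sites of $B$ satisfy (\ref{z2}). For $n\ge1$, (\ref{z1}) and (\ref{ab}) give $p_\perp\equiv o(z-a)\pmod{2^{4n-1}}$. This leaves at most $r^{1/C}$ values of $p_\perp$. For each of them, the digits of $p_\perp$ determine $a$, and hence $\xi$, modulo a power of $2$ which is at least $r^{4/C}/4$. This proves the first bound.

A border site of a cell of depth $k$ has $\xi$ or $\eta$ congruent to $ku^4+O(u^2)$ modulo $m$. So only $O(1)$ depths occur in $B$ when $r\le u^4$, and in any case at most $2u^2$ occur. Each depth gives $O(1+r^2/m^2)$ cells. Finally $u^2(1+r^2/m^2)\le2r^{1/2}$ for $u^4\le r\le u^8$.
\end{proof}

\subsection{The labels and the verifier}

The label of a block $B$ of side $r=2^n$ contains:

(a) the residues modulo $2^{100(n+2)}$ of $z$ and of the point $p$ at the lower left corner of $B$, and the letters $\theta_k$ with $k\le r^{1/2}$;

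(b) the extended symbols at the sites of $B\cap Z_n$;

(c) the rows containing a site of $B$ with row flag $1$, and likewise for columns;

(d) for each channel, each stage with $u^{1/4}\le r\le u^8$ and each cell with a border site in $B$, the part of (\ref{border}) which comes from the sites of $B$, modulo $q^L$.

Sites and cells are described by their positions relative to $B$. The verifier makes the following checks.

\begin{enumerate}
\item The data (a) agree with those of the neighbours and of the children, the positions being shifted as required, and the letters form a reduced word. At level $0$ the marker agrees with (a), and (c) agrees with the flags.

\item The data (b), (c), (d) are obtained from those of the children by restriction, union and addition. The exception is $r=u^{1/4}$, where the data (d) of that stage are computed from (b). This is possible because border sites satisfy $a\equiv b\pmod u$ and $u=2^{4n}$.

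\item The coordinate of each line in (c) is congruent modulo $r$ to an element of $K$.

\item For each channel, condition i) holds at the sites of $B$ for which $n$ is the largest integer satisfying (\ref{z1}) in that channel. The sites with $\eta\notin\ZZ$ are treated at level $0$. By Lemma \ref{coord}, (a) tells which of these sites are particles, and of which stage.

\item The four slots agree with the model at the sites of $B$ for which $n$ is the largest integer satisfying (\ref{z2}). A gate of level $j$ satisfies (\ref{z2}) with $n=2j$, so only gates with $2j\le n$ can occur there, and (a) determines them.

\item If $r=u^{1/4}$, condition ii) holds for the packets of that stage with leader in $B$. They lie in $Z_n$ and have diameter less than $r$.

\item If $r=u^8$, condition iii) holds for the cells of that stage with corner in $B$. There are $O(u^4)$ such cells, and all the sites involved lie in $B$ and its neighbours. The sum $S$ is given by (d), the sum $S^*$ by (b) since $R\ge2^{4n}$, and $V_k$ by (a).
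\end{enumerate}

At most six stages occur in (d). By Lemma \ref{sparse}, a label has $O(r^{1-3/C})$ entries, each of length polynomial in $n$. The residues (a) are precise enough for all the checks: in particular $4m\le2^{28n+2}$ when $r\ge u^{1/4}$, and $R=2^{16n}$ when $r=u^8$. The proof of Lemma \ref{sparse} lists $B\cap Z_n$ in time polynomial in $n$ per candidate site.

For a given level $j$, the residue of $a$ or of $b$ modulo $N$ determines $e$ and $h$. Hence a site has a non-zero coefficient in (\ref{bulk}) or (\ref{border}) for only $O(\log u)$ cells of a stage, and these are found in time polynomial in $n$. Everything else is done by sorting and scanning lists. So the lengths of the labels and the running time are $O(r^{1-2/C})$. By Lemma \ref{labels}, the accepted configurations of extended symbols form a sofic shift $\tilde Y$, which is not empty by the last paragraph of this section.

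\subsection{The image of $\tilde Y$}

Take the product of $\tilde Y$ with the full shift on the alphabet of $Y$, and define a letter-to-letter map as follows. We output the symbol of the alphabet of $Y$ written in $\tilde Y$, except that some components are taken from the second factor. These are the horizontal channels if the row flag is $1$, the vertical channels if the column flag is $1$, and the slot $c$ if this applies to the channels of both types $c-1$ and $c$. We show that the image is $Y$.

In an accepted labelling, check 1 defines $\omega$, $z$ and a reduced word $\theta$. Checks 2, 4, 6 and 7 give the conditions $(\mathcal C)$ in each channel. By Proposition \ref{tomo} and i), the channel agrees with the model except possibly where $a=b$. There it is free, by (\ref{ab}). By check 5, the slots agree with the model except possibly where $p_1=p_2\in K$, and there they are free. By check 3, the flags only cause free components to be replaced. So the output belongs to $Y(\omega,z,\theta)$.

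Conversely, given $(\omega,z,\theta)$, take the model and the wires of Proposition \ref{tomo}, and set the flags to $1$ exactly on the lines with coordinate in $K$. On any hierarchy, the labels (a)--(d) are accepted. By varying the second factor we obtain all of $Y(\omega,z,\theta)$. Thus $Y$ is a sofic shift. Together with Lemmas \ref{count} and \ref{push}, this proves Theorem \ref{main}. \qed

\section{Invariant clopen sets in shifts of finite type}\label{sft}

We prove Proposition \ref{nolift}. After recoding, $X$ is defined by rules on adjacent sites. By compactness, it is enough to treat a finitely generated group $\Gamma\subset\Aut(X)$ and the algebra generated by the functions $f\circ g$, $g\in\Gamma$, where $f$ is continuous, translation invariant and takes finitely many values.

We claim that there is an integer $c$ such that, for $k\ge1$, the word of $x\in X$ on $[-ck,ck]\times\{0\}$ determines $f(gx)$ for all $g$ of length at most $k$. Extend the local rules of $f$ and of a symmetric set of generators to the full shift. By compactness, there is an integer $c_0$, larger than their radii, with the following property. If a configuration obeys the rules of $X$ in a square of radius $\rho+c_0$, then in the concentric square of radius $\rho$ its images under the generators obey these rules, and the local rule of $f$ gives a constant value on it.

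Take $c=5c_0$, and suppose that $x$ and $x'$ agree on the segment. Glue the upper half of $x$ to the lower half of $x'$. The result obeys the rules in the square of radius $ck$. After applying $g$, the local rule of $f$ is therefore constant in the square of radius $3c_0k$. It gives $f(gx)$ at $(0,3c_0k)$ and $f(gx')$ at $(0,-3c_0k)$, which proves the claim.

Let $\Omega$ be a minimal $\Gamma$-invariant closed subset of the image of $x\mapsto(f(gx))_{g\in\Gamma}$. Call {\it $k$-cylinder} a non-empty subset of $\Omega$ obtained by fixing the coordinates of length at most $k$, and let $\nu(k)$ be the number of $k$-cylinders. For a cylinder $U$, let $P_U(n)$ be the number of words of length $n$ in the rows of the points of $X$ with image in $U$. This set of points is translation invariant, so $P_U$ is submultiplicative. By Fekete's lemma, $\frac1n\log P_U(n)$ converges to its infimum $h(U)$. Put $h=\inf_Uh(U)$.

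Given $\ve>0$, choose $U$ with $h(U)<h+\ve$. By the claim, distinct $k$-cylinders have no common word of length $n=2ck+1$. So $U$ contains at most $P_U(n)e^{-hn}=O(e^{\ve n})$ of them. Finitely many translates of $U$ cover $\Omega$, hence $\nu(k)=O(e^{2\ve ck})$. As $\ve$ is arbitrary, $\nu(k+1)/\nu(k)\to1$ along a subsequence.

We finish with the counting argument of [FT22]. Take the uniform measure on a set of representatives of the $(k+1)$-cylinders. This set meets every $k$-cylinder, and so does its image under a generator. So the measure and its image induce distributions on the $k$-cylinders which are within $1-\nu(k)/\nu(k+1)$ of the uniform one in total variation. A weak limit along the subsequence is $\Gamma$-invariant, and it defines the required finitely additive probability.

Finally, if $\varphi_1,\varphi_2,\varphi_3$ lifted to a cover, this probability would give mass $1/2$ to each of the preimages of $U_1,U_2,U_3$, which is impossible. \qed

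\section{An open problem}\label{open}

Proposition \ref{nolift} excludes our mechanism for planar shifts of finite type, but it concerns only translation invariant clopen sets and does not produce a characteristic measure. The following question is not settled here:

\begin{problem}
Does every shift of finite type over $\Z^2$ have a characteristic measure?
\end{problem}

\end{document}
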